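\documentclass[letterpaper,11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{condition}[theorem]{Condition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\newcommand{\e}{\mathrm e}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\EE}{\mathcal E}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Ber}{Ber}
\DeclareMathOperator{\Bin}{Bin}

\title{The Computational Threshold for Independent Sets\\ in Linear Hypergraphs is $\Theta(2^k)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider approximate counting and sampling of independent sets in $k$-uniform linear hypergraphs of maximum degree $\Delta$. The known algorithms require $\Delta=O(2^k/k^2)$, uniqueness on the hypertree ends at $\Theta(2^k/k)$, and the known hardness begins at $\Theta(2^k)$. Qiu and Wang asked which of these scales, if any, is the computational threshold. We prove that it is the last. The Glauber dynamics mixes in $O(n^2)$ steps, and there is an FPRAS, whenever
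\[
 \Delta<(1-O(1/k))\,2^{k-1},
\]
while there is no FPRAS for $\Delta\ge3\cdot2^{k-1}+1$ unless $\mathbf{NP}=\mathbf{RP}$. The tractable regime thus exceeds both the local lemma condition and the uniqueness threshold by a factor of order $k$. The same window, of ratio $3+o(1)$, holds at every fugacity $\lambda\le1$.

The proof analyzes a heat-bath chain, in which a constraint touching only one coordinate is absorbed into its local weight. In a linear hypergraph, conditioning outside the coordinates of one edge absorbs all the other edges. The remaining constraint lowers the local spectral gap by at most $(1+O(1/k))2^{1-k}$, and these losses add up when the generator is squared. The argument permits a core forest with arbitrary degrees, whose components become coordinates as in the random $k$-SAT sampler of He, Li, and Yang. It therefore also gives a sampler for Erd\H{o}s--R\'enyi hypergraphs of average degree up to $(1-o_k(1))2^{k-1}$.
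\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

An independent set of a hypergraph is a set of vertices that contains no edge. In a $k$-uniform hypergraph, the independent sets are the solutions of a monotone $k$-CNF formula. Counting them is a standard test of how far approximation algorithms can go when constraints involve many variables.

For graphs the answer is given by a phase transition. By the work of Weitz~\cite{Wei06}, Sly~\cite{Sly10}, and Sly and Sun~\cite{SS14}, the hard-core model on graphs of maximum degree $\Delta$ is tractable below the uniqueness threshold of the $\Delta$-regular tree and intractable above it.

For general hypergraphs, Bordewich, Dyer, and Karpinski~\cite{BDK08} proved rapid mixing of the Glauber dynamics for $\Delta\le k-2$. Hermon, Sly, and Zhang~\cite{HSZ19} reached $\Delta\le c\,2^{k/2}$. This is optimal up to the constant, since Bez\'akov\'a, Galanis, Goldberg, Guo, and \v{S}tefankovi\v{c}~\cite{BGGGS19} proved hardness for $\Delta\ge5\cdot2^{k/2}$. The counting and sampling local lemmas of Liu, Wang, Yin, Zhang, and Zhou~\cite{LWYZZ26} and of Jain, Mizgerd, and Pham~\cite{JMP26} now reach the same exponential scale for general constraints.

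The hard instances of~\cite{BGGGS19} have edges that share half of their vertices. This led to the study of \emph{linear} hypergraphs, in which two edges share at most one vertex; see~\cite{FGW22} for the parallel question on colorings. For independent sets in linear hypergraphs, three scales appear.
\begin{itemize}
\item For $\Delta\le c\,2^k/k^2$, the Glauber dynamics mixes rapidly~\cite{HSZ19} and there is a perfect sampler~\cite{QWZ22}. A deterministic algorithm is known for $\Delta\le2^{(1-o(1))k}$~\cite{FGWWY23}.
\item At $\Delta=\Theta(2^k/k)$, uniqueness fails on the linear hypertree (see~\cite{BGGGS19} and Remark~\ref{rem:tree}). The condition of the Lov\'asz local lemma~\cite{EL75} also ends at this scale.
\item For $\Delta\ge5\cdot2^{k-1}+1$, approximate counting is hard, as shown by Qiu and Wang~\cite{QW24}.
\end{itemize}
Qiu and Wang left the gap of order $k^2$ as an open problem, and asked which of the three scales, if any, is the true one. The graph case suggests the second. The question we address is whether algorithms can go further.
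\begin{quote}\itshape
Can independent sets of every $k$-uniform linear hypergraph be sampled and approximately counted in polynomial time at degrees of order $2^k$?
\end{quote}

\subsection{Our results}

They can. We work with the hard-core model at fugacity $\lambda\in(0,1]$, in which an independent set $I$ has weight $\lambda^{|I|}$. The uniform distribution is the case $\lambda=1$. Throughout, put
\begin{equation}\label{eq:parameters}
 p=\frac{\lambda}{1+\lambda}\le\frac12,\qquad
 \beta_k=\min\Big\{\frac12,\ \frac2k+2\e^{-(k-3)/8}\Big\},\qquad
 \eps=\frac{p^{k-1}}{1-\beta_k}.
\end{equation}
In statements about algorithms, $k$ and a rational $\lambda$ are fixed.

\begin{theorem}\label{thm:main}
Let $k\ge2$ and $\lambda\in(0,1]$, and suppose that
\[
 \Delta\,p^{k-1}<1-\beta_k .
\]
Put $\gamma=1-\Delta\eps>0$. On every $n$-vertex $k$-uniform linear hypergraph of maximum degree at most $\Delta$, the hard-core Glauber dynamics has spectral gap at least $\gamma/n$. From any initial state, it is within total variation distance $\xi$ of equilibrium after
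\[
 \Big\lceil\frac n\gamma\Big(\frac n2\ln\frac1p+\ln\frac1\xi\Big)\Big\rceil
\]
steps. The partition function of these hypergraphs has an FPRAS.
\end{theorem}

At $\lambda=1$ this covers $\Delta<2^{k-2}$ for every $k$, and $\Delta<(1-O(1/k))2^{k-1}$ for large $k$. Together with~\cite{QW24}, it determines the order of the threshold. A closer analysis of their reduction narrows the window and extends it to all $\lambda\le1$.

\begin{theorem}\label{thm:hardness}
Let $k\ge2$, let $\lambda\in(0,1]$ be rational, and suppose that $(\Delta-1)p^{k-1}\ge3$. Unless $\mathbf{NP}=\mathbf{RP}$, there is no FPRAS for the hard-core partition function of $k$-uniform linear hypergraphs of maximum degree at most $\Delta$.
\end{theorem}

Theorem~\ref{thm:main} is the empty-core case of a result that allows vertices of unbounded degree. That result applies to the random hypergraph $H(n,k,d)$, which contains each $k$-subset of $[n]$ independently with probability $d/\binom{n-1}{k-1}$.

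\begin{theorem}\label{thm:random}
For every $\delta\in(0,1)$ there is $k_0$ with the following property. Fix $k\ge k_0$, a rational $\lambda\in(0,1]$, and $d>0$ with $d\,p^{k-1}\le1-\delta$. With high probability over $H\sim H(n,k,d)$, our algorithms sample from the hard-core distribution of $H$ within any total variation error $\xi$ in time $\mathrm{poly}(n,\log(1/\xi))$, and approximate its partition function within relative error $\xi$, with probability at least $3/4$, in time $\mathrm{poly}(n,1/\xi)$.
\end{theorem}

\begin{remark}
We determine the threshold up to a factor $3+o_k(1)$; the exact constant remains open. Our mixing bound is quadratic in $n$, whereas~\cite{HSZ19} obtain $O(n\log n)$ in their smaller range of degrees.
\end{remark}

\subsection{Technique overview}

An edge correlates each of its vertices with $k-1$ others. An argument that adds these influences in absolute value pays about $kp^{k-1}$ per edge, and so stops at $\Delta p^{k-1}\approx1/k$. We use a variance comparison that pays only about $p^{k-1}$ per edge.

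\subsubsection*{Absorbing constraints into local weights.}
Our local step resembles the analysis of the core dynamics by He, Li, and Yang~\cite{HLY26}. They treat each component of a high-degree core as one coordinate of a heat-bath chain. Interactions touching a single coordinate are absorbed into its local weight and cost nothing. The variance on a small set of coordinates is then compared with the sum of the single-coordinate variances, at a price set by the interactions that remain.

When there is a core, we follow them in treating its components as coordinates. We produce the local weights differently. In~\cite{HLY26} they come from an absolutely convergent polymer expansion, which requires a condition of local lemma type. Here they come from conditioning. Fix an edge $e$ and condition on everything outside the coordinates it meets. By linearity, every other edge touches at most one of these coordinates and is absorbed. Because the constraints are monotone, an absorbed edge can forbid a vertex from being occupied but can never force it to be occupied. So the conditional law is a product measure with occupation probabilities at most $p$, subject to the one constraint $e$.

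\subsubsection*{The cost of one constraint.}
The correlations created by $e$ are all negative, so their combined effect, of order $kp^{k-1}$, is to reduce variances. The loss comes from the $k$ transitions into the forbidden configuration, and each coordinate loses only one of them. A Fourier calculation shows that the local spectral gap falls from $1$ to no less than $1-\eps$.

\subsubsection*{Summing the local comparisons.}
We combine the edges by squaring the generator. This is Knabe's method for frustration-free Hamiltonians~\cite{Kna88}, and is closely related to the Bochner-type identities of~\cite{BCDP06,KKO13}. A pair of coordinates lies in at most one edge, so the square splits over the edges with no double counting. Each vertex loses $\eps$ for each edge containing it. That negative interactions can permit mixing beyond uniqueness was shown for random regular graphs by Chen, Chen, Chen, Yin, and Zhang~\cite{CCCYZ25}. Our main theorem needs no randomness or spectral assumption on the instance.

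\subsubsection*{A core with unbounded degrees.}
Separating the high-degree part of a random instance goes back to work such as~\cite{MS10,GGGY21}. A core component may meet arbitrarily many edges, so it cannot afford a loss of $\eps$ for each. We show that the loss from an edge acts only in the direction of the vertex where the edge enters the component. On a forest these directions are almost orthogonal, whatever the degrees, by a second-moment calculation of Kesten--Stigum type~\cite{KS66}.

\subsection{Organization}
Section~\ref{sec:prelim} sets up notation and the operators we use. Section~\ref{sec:structure} defines nice decompositions, bounds correlations inside the core, and constructs the core of a random hypergraph. Section~\ref{sec:mixing} proves the spectral gap bound. Section~\ref{sec:hardness} proves Theorem~\ref{thm:hardness}, and Section~\ref{sec:together} derives Theorems~\ref{thm:main} and~\ref{thm:random}. For Theorem~\ref{thm:main} alone, Sections~\ref{sec:forest} and~\ref{sec:random} can be skipped.

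\subsection*{AI disclosure}
This manuscript, including its proofs, was produced by an AI system.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notations}
We write $[n]=\{1,\dots,n\}$, and $\one$ for the all-ones vector. For self-adjoint operators, $A\succeq B$ means that $A-B$ is positive semidefinite. The norm of a matrix is its spectral norm.

\subsection{Hypergraphs and the hard-core model}
Let $H=(V,\EE)$ be a $k$-uniform hypergraph with $|V|=n$. Its \emph{incidence graph} is the bipartite graph joining $v\in V$ to $e\in\EE$ when $v\in e$. A \emph{cycle} of $H$ is a cycle of the incidence graph, and its \emph{length} is the number of members of $\EE$ on it. Thus $H$ is linear if and only if it has no cycle of length two. A \emph{forest} is a hypergraph with no cycle. A cycle of length at least three is \emph{loose} if consecutive edges share exactly one vertex and other pairs of its edges are disjoint.

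The hard-core distribution $\mu$ gives an independent set $I$ probability $\lambda^{|I|}/Z_H$. We let $X\in\{0,1\}^V$ be the indicator vector of a sample, and call $v$ \emph{occupied} if $X_v=1$. Subsets of independent sets are independent, so
\begin{equation}\label{eq:local-uniformity}
 \Pr[X_v=1\mid X_{V\setminus\{v\}}]\in\{0,p\}.
\end{equation}
Since $\lambda\le1$ and $Z_H\le(1+\lambda)^n$, every independent set has probability at least $p^n$.

\subsection{Heat-bath chains and conditional expectations}
Let $B_1,\dots,B_s$ be a partition of $V$ into \emph{blocks}. On $L^2(\mu)$ define
\[
 P_if=\E[f\mid X_{V\setminus B_i}],\qquad Q_i=I-P_i,\qquad L=\sum_{i=1}^sQ_i .
\]
The operators $P_i$ and $Q_i$ are orthogonal projections, and $\langle f,Q_if\rangle=\E\Var(f\mid X_{V\setminus B_i})$. The \emph{heat-bath chain} picks a uniformly random block and resamples it from its conditional law. Its transition operator is $K=I-L/s$. When all blocks are singletons, this is the Glauber dynamics.

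\begin{lemma}\label{lem:gap}
If $L^2\succeq\gamma L$ with $\gamma>0$, then $K$ has spectral gap at least $\gamma/s$, and for every state $x$,
\[
 d_{\mathrm{TV}}\big(K^t(x,\cdot),\mu\big)\le\tfrac12\,p^{-n/2}\,\e^{-\gamma t/s}.
\]
\end{lemma}
\begin{proof}
The chain is reversible and can reach the empty set from every state, so the kernel of $L$ consists of the constants. By hypothesis, every nonzero eigenvalue of $L$ is at least $\gamma$. As an average of projections, $K$ is positive semidefinite. Its nontrivial eigenvalues therefore lie in $[0,1-\gamma/s]$. The standard $L^2$ estimate~\cite[Chapter~12]{LP17} bounds the distance by $\frac12\mu(x)^{-1/2}(1-\gamma/s)^t$.
\end{proof}

We also use an elementary fact. If $\sigma$-algebras $\mathcal A$ and $\mathcal B$ are conditionally independent given $\mathcal C\subseteq\mathcal A\cap\mathcal B$, then
\begin{equation}\label{eq:commute}
 \E\big[\E[f\mid\mathcal A]\mid\mathcal B\big]=\E[f\mid\mathcal C]=\E\big[\E[f\mid\mathcal B]\mid\mathcal A\big].
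\end{equation}
In particular, the two conditional expectations commute.

\section{Structural Properties of the Core}\label{sec:structure}

\subsection{Nice decompositions}
Suppose that each edge of $H$ is labeled either \emph{core} or \emph{good}. From now on, the blocks $B_1,\dots,B_s$ are the connected components formed by the core edges. A vertex lying in no core edge is a block by itself.

\begin{condition}[Nice decomposition]\label{cond:nice}
The labeling is \emph{$\Delta$-nice} if every cycle of $H$ contains at least three good edges, and every vertex lies in at most $\Delta$ good edges.
\end{condition}

A linear hypergraph of maximum degree at most $\Delta$ is $\Delta$-nice with all edges good. The condition places no bound on the number of core edges at a vertex, and it is preserved under deletion of edges.

\begin{lemma}\label{lem:structure}
For a $\Delta$-nice labeling, the following hold.
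\begin{enumerate}
\item[(a)] The core edges form a forest.
\item[(b)] A good edge meets each block in at most one vertex.
\item[(c)] Two distinct blocks are both met by at most one good edge.
\end{enumerate}
\end{lemma}
\begin{proof}
A cycle of core edges would contain no good edge, which gives (a). If a good edge contained two vertices of one block, a core path between them would close a cycle with one good edge. Suppose that good edges $e\ne e'$ both meet blocks $B\ne B'$. Join $e\cap B$ to $e'\cap B$ by a core path in $B$, possibly a single vertex, and do the same in $B'$. These paths form a cycle with $e$ and $e'$, and it has only two good edges.
\end{proof}

\subsection{Correlations inside a core component}\label{sec:forest}
For $k\ge10$ put
\begin{equation}\label{eq:eta}
 \tau_k=\sqrt{k\,2^{1-k}},\qquad \eta_k=(1-\tau_k)^{-4}=1+o_k(1).
\end{equation}
The next bound does not depend on the degrees. The reason is that a vertex under pressure from many edges is rarely occupied, and so carries little information between its neighbors.

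\begin{lemma}\label{lem:forest}
Let $k\ge10$, and let $X$ follow the hard-core distribution of a $k$-uniform forest at fugacity $\lambda\le1$. Put $\sigma_u^2=\Var(X_u)$ and $Y_u=(X_u-\E X_u)/\sigma_u$. Then $\Cov(Y)\preceq\eta_kI$. Consequently, for every function $f$,
\begin{equation}\label{eq:bessel}
 \sum_u\Cov(f,Y_u)^2\le\eta_k\Var(f).
\end{equation}
\end{lemma}
\begin{proof}
Put $a=2^{2-k}$ and root each component. Let $q_u\in(0,p]$ be the occupation probability of $u$ in the model on the subtree rooted at $u$. For an edge $e$ with parent vertex $v$, set $\omega_e=\prod_{u\in e\setminus\{v\}}q_u$. Let $b_v$ be the sum of $\omega_e$ over the child edges of $v$. Then
\begin{equation}\label{eq:tree-recursion}
 \frac{q_v}{1-q_v}=\lambda\prod_{e\text{ child edge of }v}(1-\omega_e)\le\e^{-b_v}.
\end{equation}
A sample can be generated from the roots downward, one edge at a time. Given everything generated earlier, the children in $e$ have law $\bigotimes_u\Ber(q_u)$ if $X_v=0$. If $X_v=1$, they have this law conditioned on not all being occupied. Hence, for a child $u\in e$,
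\[
 \E[X_u\mid X_v]=q_u-h_uX_v,\qquad h_u=\frac{\omega_e(1-q_u)}{1-\omega_e}\le\omega_e\le a\,q_u .
\]
It follows that $(1-a)q_u\le\E X_u\le q_u$, and therefore
\begin{equation}\label{eq:sigma}
 (1-a)\,q_u(1-q_u)\le\sigma_u^2\le q_u .
\end{equation}
These bounds also hold at a root, where $\E X_u=q_u$.

Let $\zeta_u=(X_u-\E[X_u\mid X_v])/\sigma_u$ when $u$ has parent vertex $v$, and $\zeta_u=Y_u$ when $u$ is a root. Then $(I+M)Y=\zeta$, where $M_{uv}=h_u\sigma_v/\sigma_u$ if $v$ is the parent vertex of $u$, and all other entries vanish.

Each row of $M$ has at most one nonzero entry, so $\|M\|^2=\max_v\sum_uM_{uv}^2$. By \eqref{eq:sigma} and $\omega_e\le a\,q_u$,
\[
 \frac{h_u^2}{\sigma_u^2}\le\frac{\omega_e^2(1-q_u)}{(1-\omega_e)^2(1-a)\,q_u}\le\frac{a\,\omega_e}{(1-a)^2}.
\]
Also $\sigma_v^2\le\e^{-b_v}$ by \eqref{eq:tree-recursion} and \eqref{eq:sigma}. Since $b\,\e^{-b}\le1/\e$,
\[
 \|M\|^2\le\max_v\frac{(k-1)\,a}{(1-a)^2}\,b_v\e^{-b_v}\le\frac{ka}2=\tau_k^2 .
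\]

The variables $\zeta_u$ generated at one edge have conditional mean zero given all earlier ones. So $\Cov(\zeta)$ is block diagonal, with one diagonal block for each root and each edge. Conditioning on an event of probability $1-\omega_e$ multiplies a variance by at most $(1-\omega_e)^{-1}$. Thus, for real coefficients $c_u$ on the children in $e$,
\[
 \Var\Big(\sum_uc_u\zeta_u\Big)\le\frac1{1-\omega_e}\sum_uc_u^2\,\frac{q_u(1-q_u)}{\sigma_u^2}\le\frac1{(1-a)^2}\sum_uc_u^2 .
\]
Therefore $\Cov(Y)\preceq(1-a)^{-2}(1-\tau_k)^{-2}I\preceq\eta_kI$, because $a\le\tau_k$.

For \eqref{eq:bessel}, take $c_u=\Cov(f,Y_u)$. Cauchy--Schwarz gives $\|c\|^2=\Cov(f,\sum_uc_uY_u)\le\sqrt{\eta_k\Var(f)}\,\|c\|$.
\end{proof}

\subsection{High-degree separation in random hypergraphs}\label{sec:random}

\begin{lemma}\label{lem:random}
Fix $\delta\in(0,1)$, and let $k$ be sufficiently large in terms of $\delta$. Put $D=p^{-(k-1)}$ and $\Delta=\lfloor(1-\delta/2)D\rfloor$, and let $d\le(1-\delta)D$. There is a polynomial-time algorithm which, with high probability over $H\sim H(n,k,d)$, finds at most $\log_2\log_2n$ edges whose deletion leaves a hypergraph with a $\Delta$-nice labeling, and finds that labeling.
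\end{lemma}
\begin{proof}
Call a vertex \emph{high} if its degree exceeds $\Delta$. Label an edge core if it contains a high vertex, and good otherwise. These labels are never changed. Every vertex lies in at most $\Delta$ good edges. A \emph{defect} is either a pair of edges sharing at least two vertices, or a loose cycle with at most two good edges.

The algorithm looks for a set of at most two good edges which, together with the core edges, contains a cycle. If there is one, it takes a shortest cycle $C$ in this subhypergraph, deletes one edge of $C$, and repeats. When it stops, the labeling is $\Delta$-nice.

We claim that $C$ is a defect. This is clear if its length $\ell$ is two. Otherwise $C$ has no chord in the incidence graph. Moreover, no vertex off $C$ lies in two edges of $C$, since this would give a cycle with at most $\ell+2<2\ell$ nodes. Hence $C$ is loose. Each round thus destroys a defect of the original hypergraph. By Markov's inequality, it suffices to bound the expected number of defects independently of $n$.

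The expected number of edges through two given vertices is $d(k-1)/(n-1)$. So the expected number of pairs sharing two vertices is at most $d^2k^2$, and the expected number of loose cycles of length $\ell$ is at most $(2dk)^\ell$.

Condition on the presence of a given loose cycle of length $\ell\ge3$. Each vertex lies in at most two of its edges. If the cycle is a defect, its edges therefore contain a set $T$ of $t=\lceil(\ell-2)/2\rceil\ge\ell/6$ high vertices. There are at most $2^{k\ell}$ choices of $T$. For a fixed choice, let $U$ be the sum of $|f\cap T|$ over the edges $f$ of $H$ that are not on the cycle. If all of $T$ is high, then $U\ge(\Delta-1)t$.

The variable $U$ is a sum of independent terms in $[0,k]$, and $\E U\le dt$. With $\theta=\delta/(4k)$, convexity gives
\[
 \E\,\e^{\theta U}\le\exp\Big(dt\,\frac{\e^{\theta k}-1}k\Big)\le\exp\big(\theta t(1-3\delta/4)D\big).
\]
For large $k$ we have $\Delta-1\ge(1-2\delta/3)D$, because $D\ge2^{k-1}$. Hence
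\[
 \Pr[U\ge(\Delta-1)t]\le\exp\Big(-\frac{\theta tD\delta}{12}\Big)\le\exp\Big(-\frac{\delta^2D\ell}{288k}\Big).
\]
The expected number of loose defects is consequently at most
\[
 \sum_{\ell\ge3}\Big(2Dk\,2^k\exp\Big(-\frac{\delta^2D}{288k}\Big)\Big)^\ell .
\]
For large $k$, the base is at most $1/2$ for all $D\ge2^{k-1}$, so the sum is at most $1$.
\end{proof}

\section{Rapid Mixing of the Heat-bath Dynamics}\label{sec:mixing}

In this section $H$ has a $\Delta$-nice labeling, and $L$ is defined by its blocks.

\begin{theorem}[Spectral gap]\label{thm:gap}
Set $\eta=1$ if there are no core edges. Otherwise assume $k\ge10$ and set $\eta=\eta_k$. Then
\[
 L^2\succeq(1-\Delta\eps\eta)\,L .
\]
\end{theorem}

We first treat one constraint on independent bits, then one edge of $H$, and finally sum over the edges.

\subsection{A product measure with one constraint}

\begin{lemma}\label{lem:one-constraint}
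Let $p_1,\dots,p_k\in[0,p]$, let $\nu=\bigotimes_i\Ber(p_i)$, and let $\pi$ be $\nu$ conditioned on $x\ne\one$. For every function $f$,
\begin{equation}\label{eq:one-constraint}
 (1-\eps)\Var_\pi(f)\le\sum_{i=1}^k\E_\pi\Var_\pi(f\mid x_{-i}),
\end{equation}
where $x_{-i}$ denotes all coordinates other than $i$.
\end{lemma}
\begin{proof}
If some $p_i=0$, then $\pi=\nu$ is a product measure, and \eqref{eq:one-constraint} holds even with $\eps=0$ by the Efron--Stein inequality. So assume that all $p_i$ are positive. Put $\theta_i=1-p_i\ge1/2$ and $p_*=\prod_ip_i$, and note that $0<\eps\le1$. Let $\one^i$ be $\one$ with its $i$-th coordinate changed to zero.

We are free to choose the value of $f$ at the forbidden point. Set
\[
 f(\one)=\frac{\sum_i\theta_if(\one^i)}{\sum_i\theta_i},\qquad z_i=f(\one)-f(\one^i),\qquad N=\sum_i\theta_iz_i^2 .
\]
With this choice,
\begin{equation}\label{eq:centered}
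 \sum_i\theta_iz_i=0 .
\end{equation}
Expand $f=\sum_{S\subseteq[k]}\hat f(S)\varphi_S$ in the orthonormal basis $\varphi_S=\prod_{i\in S}(x_i-p_i)/\sqrt{p_i\theta_i}$ of $L^2(\nu)$. Then
\begin{align*}
 (1-p_*)\Var_\pi(f)&\le\Var_\nu(f)=\sum_{S\ne\emptyset}\hat f(S)^2,\\
 (1-p_*)\sum_i\E_\pi\Var_\pi(f\mid x_{-i})&=\sum_S|S|\,\hat f(S)^2-p_*N .
\end{align*}
For the second line, recall that $\sum_S|S|\hat f(S)^2=\sum_i\E_\nu\Var_\nu(f\mid x_{-i})$. Under $\pi$ we lose exactly the terms with $x_{-i}=\one$, and the $i$-th of these equals $(p_*/p_i)\,p_i\theta_iz_i^2$. It therefore suffices to prove
\begin{equation}\label{eq:goal}
 p_*N\le F,\qquad\text{where}\quad F=\sum_{S\ne\emptyset}(|S|-1+\eps)\,\hat f(S)^2 .
\end{equation}

The difference $\varphi_S(\one)-\varphi_S(\one^i)$ equals $\varphi_S(\one)/\theta_i$ if $i\in S$, and is zero otherwise. Writing $z(S)=\sum_{i\in S}z_i$, we obtain
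\[
 N=\sum_i\theta_iz_i\big(f(\one)-f(\one^i)\big)=\sum_{S\ne\emptyset}\hat f(S)\,\varphi_S(\one)\,z(S).
\]
Let $\mathbf S$ contain each $i$ independently with probability $\theta_i$. Then $p_*\varphi_S(\one)^2=\Pr[\mathbf S=S]$, so Cauchy--Schwarz gives
\[
 p_*N^2\le F\,G,\qquad\text{where}\quad G=\sum_{S\ne\emptyset}\Pr[\mathbf S=S]\,\frac{z(S)^2}{|S|-1+\eps}.
\]
Thus \eqref{eq:goal} follows once we show that $G\le N$.

The sets of size one contribute
\[
 \frac1\eps\sum_i\theta_iz_i^2\prod_{j\ne i}p_j\le\frac{p^{k-1}}\eps N=(1-\beta_k)N .
\]
It remains to show that the larger sets contribute at most $\beta_kN$. By \eqref{eq:centered}, $z(\mathbf S)$ has mean zero, so
\begin{equation}\label{eq:second-moment}
 \E\,z(\mathbf S)^2=\sum_ip_i\theta_iz_i^2\le N/2 .
\end{equation}
Their denominators are at least one, so their contribution is at most $N/2$.

For the other bound in the definition of $\beta_k$, put $m=\lceil k/4\rceil$. By \eqref{eq:second-moment}, the sets with $|S|>m$ contribute at most $N/(2m)\le2N/k$. For $2\le|S|\le m$ we use $z(S)^2/(|S|-1)\le2\sum_{i\in S}z_i^2$. Since all $\theta_j\ge1/2$, these sets contribute at most
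\[
 2\sum_i\theta_iz_i^2\,\Pr\big[|\mathbf S\setminus\{i\}|\le m-1\big]\le2N\Pr\big[\Bin(k-1,\tfrac12)\le k/4\big]\le2N\e^{-(k-3)/8}.
\]
The last step is Hoeffding's inequality, together with $(k-2)^2\ge(k-1)(k-3)$. Hence $G\le N$.
\end{proof}

\subsection{Variance comparison on one edge}
For a good edge $e$, let $J(e)$ be the set of indices of the blocks that it meets, and put $L_e=\sum_{i\in J(e)}Q_i$. For a vertex $u\in B_i$ define
\[
 R_uf=\E[f\mid X_{V\setminus B_i},X_u]-P_if .
\]
This is an orthogonal projection. It retains the part of $Q_if$ that is explained by the occupation of $u$. If $B_i=\{u\}$, then $R_u=Q_i$.

\begin{lemma}\label{lem:edge}
For every good edge $e$, we have $L_e^2-L_e\succeq-\eps\sum_{u\in e}R_u$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:structure}(b), the set $J(e)$ has $k$ elements, and $e\cap B_i$ is a single vertex $u_i$ for each $i\in J(e)$. Put $W=\bigcup_{i\in J(e)}B_i$ and condition on $X_{V\setminus W}$.

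By Lemma~\ref{lem:structure}(b) and (c), every other good edge meets $W$ in at most one vertex. It forbids that vertex from being occupied if its remaining vertices are all occupied, and otherwise has no effect. Core edges lie inside blocks. So all edges except $e$ can be absorbed into local weights. Precisely, $X_W$ has law
\begin{equation}\label{eq:absorbed}
 \bigotimes_{i\in J(e)}\nu_i\quad\text{conditioned on }X_e\ne\one,
\end{equation}
where $\nu_i$ is the hard-core distribution of the core edges in $B_i$, with the forbidden vertices unoccupied. By \eqref{eq:local-uniformity}, the probability $p_i=\nu_i(X_{u_i}=1)$ is at most $p$.

For $i\in J(e)$ let $\Pi_if=\E[f\mid X_{V\setminus B_i},X_{u_i}]$, so that
\[
 \Pi_iP_i=P_i\Pi_i=P_i,\qquad Q_i\Pi_i=R_{u_i}.
\]
Take $j\in J(e)\setminus\{i\}$. By \eqref{eq:absorbed}, $X_{B_i}$ and $X_{B_j}$ are independent given $X_{u_i}$ and $X_{V\setminus(B_i\cup B_j)}$. They remain so if $X_{u_j}$ is also given. By \eqref{eq:commute}, $\Pi_i$ commutes with $P_j$ and with $\Pi_j$. Thus the $\Pi_i$ commute with each other and with $L_e$. Their product $\Pi$ is the conditional expectation given $X_{V\setminus W}$ and $X_e$.

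The kernel of $\Pi$ is an orthogonal sum of joint eigenspaces of the $\Pi_i$, each invariant under $L_e$. On each of them some $\Pi_i$ vanishes. Then $P_i=P_i\Pi_i$ vanishes too, so $L_e\succeq Q_i=I$ there. Hence $L_e^2-L_e\succeq0$ on the kernel of $\Pi$.

The range of $\Pi$ consists of the functions of $X_{V\setminus W}$ and $X_e$. For fixed $X_{V\setminus W}$, the vector $X_e$ has the law $\pi$ of Lemma~\ref{lem:one-constraint}, and the quadratic form of $L_e$ is the right side of \eqref{eq:one-constraint}. So every nonzero eigenvalue of $L_e$ on this range is at least $1-\eps$, which gives $L_e^2-L_e\succeq-\eps L_e$ there.

Combining the two subspaces,
\[
 L_e^2-L_e\succeq-\eps L_e\Pi=-\eps\sum_{i\in J(e)}R_{u_i}\Pi\succeq-\eps\sum_{i\in J(e)}R_{u_i}.
\]
The last step holds because $R_{u_i}$ and $\Pi$ are commuting projections.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:gap}}

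\begin{proof}[Proof of Theorem~\ref{thm:gap}]
Since each $Q_i$ is a projection,
\[
 L^2-L=\sum_{i\ne j}Q_iQ_j,\qquad L_e^2-L_e=\sum_{\substack{i,j\in J(e)\\ i\ne j}}Q_iQ_j .
\]
Suppose that no good edge meets both $B_i$ and $B_j$. Then $X_{B_i}$ and $X_{B_j}$ are independent given all other vertices. By \eqref{eq:commute}, $Q_i$ and $Q_j$ commute, so $Q_iQ_j\succeq0$. Every other pair $\{i,j\}$ lies in $J(e)$ for exactly one good edge $e$, by Lemma~\ref{lem:structure}(c). Lemma~\ref{lem:edge} and the bound on the number of good edges at a vertex now give
\begin{equation}\label{eq:sum}
 L^2-L\succeq\sum_{e\text{ good}}(L_e^2-L_e)\succeq-\Delta\eps\sum_{u\in V}R_u .
\end{equation}
If there are no core edges, then $\sum_uR_u=L$ and the proof is complete.

In general, fix a block $B_i$ and condition on $X_{V\setminus B_i}$. By Lemma~\ref{lem:structure}(b), the good edges can only forbid individual vertices of $B_i$. Delete these vertices together with the core edges containing them. By Lemma~\ref{lem:structure}(a), the conditional law of the remaining vertices is the hard-core distribution of a $k$-uniform forest.

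Under this conditioning, $R_u$ is zero if $u$ was deleted. Otherwise it is the projection onto the normalized variable $Y_u$ of Lemma~\ref{lem:forest}. Apply \eqref{eq:bessel} and average over the conditioning to get
\[
 \sum_{u\in B_i}\langle f,R_uf\rangle\le\eta_k\,\E\Var(f\mid X_{V\setminus B_i})=\eta_k\langle f,Q_if\rangle .
\]
Thus $\sum_uR_u\preceq\eta_kL$, and \eqref{eq:sum} proves the theorem.
\end{proof}

\section{Hardness above the Window}\label{sec:hardness}

We use the reduction of Qiu and Wang~\cite{QW24}; our contribution here is only the estimate of its non-uniqueness region. For $w\in(0,1]$ and a graph $G$, let
\[
 Z_G(\lambda,w)=\sum_{S\subseteq V(G)}\lambda^{|S|}(1-w)^{e(S)},
\]
where $e(S)$ counts the edges inside $S$. This is the partition function of an antiferromagnetic two-spin system. Its recursion on the $\Delta$-regular tree is
\[
 g(x)=\lambda\Big(1-\frac{wx}{1+x}\Big)^{\Delta-1}.
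\]
The map $g$ has a unique positive fixed point $x$, and the system is in the non-uniqueness region when $|g'(x)|>1$; see~\cite{SST14}.

\begin{theorem}[Sly and Sun~\cite{SS14}]\label{thm:SS}
Fix $\Delta\ge3$ and $(\lambda,w)$ in the non-uniqueness region of the $\Delta$-regular tree. Unless $\mathbf{NP}=\mathbf{RP}$, there is no FPRAS for $Z_G(\lambda,w)$ on $\Delta$-regular graphs.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:hardness}]
The hypothesis implies $\Delta\ge7$. Given a $\Delta$-regular graph $G$, add $k-2$ new vertices to each edge. The result $H$ is $k$-uniform and linear, with maximum degree $\Delta$. Summing over the new vertices gives
\[
 Z_H=(1+\lambda)^{(k-2)|E(G)|}\,Z_G(\lambda,w),\qquad w=p^{k-2}.
\]
By Theorem~\ref{thm:SS}, it suffices to show that $|g'(x)|>1$ at the fixed point $x\le\lambda\le1$.

Put $y=x/(1+x)$ and $t=(\Delta-1)wy/(1-wy)$. Differentiation gives $|g'(x)|=t/(1+x)$. Suppose for a contradiction that $t\le1+x$. Then
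\[
 \ln\frac\lambda x=-(\Delta-1)\ln(1-wy)\le t\le1+x,\qquad(\Delta-1)\,wy\le1+x .
\]
These inequalities say that
\[
 \lambda\le x\e^{1+x},\qquad(\Delta-1)\,p^{k-1}\le\frac{p(1+x)^2}x .
\]
We show that the last expression is less than $3$.

If $x\ge0.28$, use $p\le1/2$ and the fact that $(1+x)^2/x$ decreases on $(0,1]$. The expression is then at most $1.28^2/0.56<3$. If $x<0.28$, the bound on $\lambda$ shows that it is at most
\[
 \frac{(1+x)^2\e^{1+x}}{1+x\e^{1+x}}.
\]
This is less than $3$ exactly when $\e^{1+x}(1-x+x^2)<3$. The left side has derivative $\e^{1+x}(x+x^2)>0$ and is below $2.88$ at $x=0.28$. Both cases contradict $(\Delta-1)p^{k-1}\ge3$.
\end{proof}

\begin{remark}\label{rem:tree}
A similar calculation confirms that Theorem~\ref{thm:main} passes the uniqueness threshold. At $\lambda=1$, the recursion on the $\Delta$-regular linear hypertree is $x\mapsto(1-\omega)^{\Delta-1}$, where $\omega=(x/(1+x))^{k-1}$. At its fixed point, put $t=(\Delta-1)\omega/(1-\omega)$. The derivative there has absolute value $(k-1)t/(1+x)$. If this is at most one, then $t\le2/(k-1)$ and $x\ge\e^{-t}$, so $\omega\ge\e^{-2}2^{1-k}$ and
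\[
 \Delta-1\le t/\omega\le\e^2\,2^k/(k-1).
\]
For all larger degrees the fixed point is repelling, and uniqueness fails.
\end{remark}

\section{Putting All Together: Sampling and Counting}\label{sec:together}

\begin{proposition}\label{prop:algorithm}
Suppose that we are given a $k$-uniform hypergraph $H$, a set of $r$ of its edges, and a $\Delta$-nice labeling of the hypergraph $H'$ obtained by deleting them. Let $\eta$ be as in Theorem~\ref{thm:gap}, and assume that $\gamma=1-\Delta\eps\eta>0$. Then one can
\begin{enumerate}
\item[(a)] sample from the hard-core distribution of $H$ within total variation error $\xi$, in time polynomial in $n$, $2^r$, $1/\gamma$ and $\log(1/\xi)$;
\item[(b)] approximate $Z_H$ within relative error $\xi$, with probability at least $3/4$, in time polynomial in $n$, $2^r$, $1/\gamma$ and $1/\xi$.
\end{enumerate}
\end{proposition}
\begin{proof}
A heat-bath update on $H'$ samples the hard-core model on a forest. It is carried out in polynomial time by computing the values $q_u$ from \eqref{eq:tree-recursion} and then sampling downward from the roots. By Theorem~\ref{thm:gap} and Lemma~\ref{lem:gap}, polynomially many updates produce a sample for $H'$ with error at most $\xi2^{-r-2}$.

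Accept the sample if it contains none of the $r$ deleted edges. For an exact sample, the conditional law given acceptance is the hard-core distribution of $H$. Acceptance has probability at least $2^{-r}$, as one sees by choosing a vertex in each deleted edge and applying \eqref{eq:local-uniformity} repeatedly. Hence the approximate sample is accepted with probability at least $2^{-r-1}$, and its conditional law has error at most $\xi/2$. Make $\lceil2^{r+1}\ln(2/\xi)\rceil$ independent attempts and output the first accepted sample, or the empty set if there is none. This proves (a).

For (b), order the vertices as $v_1,\dots,v_n$. Let $H_j$ have vertex set $\{v_1,\dots,v_j\}$ and the edges of $H$ contained in it. Each $H_j$ inherits the hypotheses, and
\[
 \frac{Z_{H_{j-1}}}{Z_{H_j}}=\Pr\nolimits_{H_j}[X_{v_j}=0]\ge\frac12,\qquad Z_{H_0}=1 .
\]
Using (a), estimate each ratio within relative error $\xi/(4n)$, with failure probability at most $1/(4n)$. By Hoeffding's inequality, polynomially many samples suffice. The reciprocal of the product of these estimates is the required approximation, as in~\cite{JVV86}.
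\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Label all edges good. This labeling is $\Delta$-nice, the blocks are the $n$ vertices, and the heat-bath chain is the Glauber dynamics. Theorem~\ref{thm:gap} gives $L^2\succeq(1-\Delta\eps)L$. The spectral gap and mixing bounds follow from Lemma~\ref{lem:gap}. The FPRAS is Proposition~\ref{prop:algorithm} with $r=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:random}]
With high probability, Lemma~\ref{lem:random} supplies $r\le\log_2\log_2n$ edges and a $\Delta$-nice labeling of the rest, where $\Delta p^{k-1}\le1-\delta/2$. Since $\beta_k\to0$ and $\eta_k\to1$,
\[
 1-\Delta\eps\eta_k\ge1-\frac{(1-\delta/2)\,\eta_k}{1-\beta_k}\ge\frac\delta4
\]
for all sufficiently large $k$. Proposition~\ref{prop:algorithm} completes the proof.
\end{proof}

\end{document}
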